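\documentclass[paper=A4,11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textnormal{(\roman*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\newcommand{\GC}{\mathsf{GC}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Tw}{\mathsf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Aut}{Aut}

\title{Mapping class groups and non-vanishing in the odd commutative graph complex}
\author{Claude}
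\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct cocycles in Kontsevich's odd commutative graph complex $\GC_3$ by sliding double edges around disjoint cycles of a trivalent graph. We detect them, and their Lie brackets with the theta graph, in the homology of mapping class groups of punctured surfaces. It follows that $H^k(\GC_3)$ is infinite-dimensional in every degree $k\leq -3$, except possibly $k=-4,-5,-8$. More precisely, it is non-zero in every loop order above a bound which is linear in $|k|$. As an application, for odd $d\geq 3$ the space of homotopy automorphisms of the rationalised little $d$-discs operad has non-zero homotopy groups in all but finitely many degrees.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The cocycles in this paper all come from one relation between trivalent graphs. Let $\Gamma$ be such a graph, and let $h$ be a half-edge which lies on the edge $e$ and ends at the vertex $v$. Write $\Gamma_e$ for $\Gamma$ with a \emph{bubble} (a double edge) inserted into $e$, and $\Gamma_v$ for $\Gamma$ with $v$ replaced by a triangle. In the odd commutative graph complex one has
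\begin{equation}\label{eq:basic}
  \delta\Gamma_h=\Gamma_e-2\Gamma_v ,
\end{equation}
where the graph $\Gamma_h$ has a single vertex of valence four. So a bubble can be moved across a vertex at the cost of a coboundary, as is familiar from the theory of Vassiliev invariants \cite{Vog}. If the bubble is moved all the way around a cycle, the graphs $\pm\Gamma_h$ met on the way add up to a cocycle. Doing this along $j$ disjoint cycles at once gives a cocycle of degree $-3-j$, which we call a \emph{sliding cocycle}.

We prove that for suitable graphs these cocycles are non-trivial, and that so are their brackets with the theta graph. This produces infinitely many classes in all degrees $k\leq-3$ but three.

\subsection{Cohomology of the odd graph complex}

Kontsevich's complex $\GC_3$ \cite{Kon} is a differential graded Lie algebra built from connected oriented graphs. A graph with $m$ edges and $\ell$ loops has degree $k=m-3\ell$. We write $\gr_\ell H^k(\GC_3)$ for the cohomology in this bidegree. For $\ell\geq3$ it vanishes unless $-\ell\leq k\leq -3$.

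There are general results at both ends of this range. The top degree $k=-3$ consists of trivalent graphs modulo the IHX relation, and Lie algebra weight systems show that it is non-zero in all loop orders $\ell\geq 2$ \cite{BN,Vog}. Naef and Willwacher \cite{NW} recently proved that the bottom degree $k=-\ell$ vanishes unless $\ell=3$ or $6$.

In between there must be many classes. This follows from the Euler characteristic \cite{Bor}, or from the spectral sequence of Khoroshkin, Willwacher and \v{Z}ivkovi\'c \cite{KWZ}, whose first differential is the bracket with the theta graph $\Theta$. Neither argument determines their degrees. Computer calculations reach $11$ loops \cite{BNM,BW,Wil}. They find cohomology in degrees $-3$, $-6$ and $-9$, and probably one class in degree $-7$. Brown, Hu and Panzer \cite{BHP} defined infinitely many cocycles in degrees $-6\leq k\leq-3$ by integrating Pfaffian forms, and showed that the first one in degree $-6$ is non-trivial. To our knowledge, $H^k(\GC_3)$ was not known to be infinite-dimensional for any $k<-3$.

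\begin{thm}\label{thm:main}
There is a constant $C$ with the following property. If $k\leq-3$ and $k\notin\{-4,-5,-8\}$, then
\[
  \gr_\ell H^k(\GC_3)\neq0\qquad\text{for all }\ \ell\geq C|k| .
\]
In particular, $H^k(\GC_3)$ is infinite-dimensional for all such $k$.
\end{thm}

Thus the cohomology is non-zero in a positive proportion of the bidegrees $-\ell\leq k\leq-3$. For degree reasons, it is not generated by $H^{-3}(\GC_3)$ as a Lie algebra. We deduce Theorem~\ref{thm:main} from the following statement.

\begin{thm}\label{thm:bracket}
There is a constant $C$ with the following property. Let $k=-3$, or let $k\leq-7$ be odd. Then for all $\ell\geq C|k|$ the map
\[
  [\Theta,\cdot\,]\colon\ \gr_\ell H^k(\GC_3)\longrightarrow\gr_{\ell+2}H^{k-3}(\GC_3)
\]
is non-zero on the class of some sliding cocycle.
\end{thm}

Let $d\geq3$ be odd, and let $\Aut^h(E_d^{\Q})$ be the space of homotopy automorphisms of the rationalised little $d$-discs operad. By a theorem of Fresse, Turchin and Willwacher \cite[Corollary~5]{FTW}, its homotopy group in degree $(d-3)\ell-k$ contains $\gr_\ell H^k(\GC_3)$. For $d\geq5$ we let $k$ run through $d-3$ consecutive values below $-8$, and for $d=3$ through all values below $-8$. This gives:

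\begin{corollary}
For every odd $d\geq3$, we have $\pi_i\Aut^h(E_d^{\Q})\neq0$ for all but finitely many $i$.
\end{corollary}

\subsection{Detection by mapping class groups}

Let $\Sigma$ be a closed surface. Summing over all cellular embeddings of a graph into $\Sigma$ defines a map
\begin{equation}\label{eq:rho}
  \rho_\Sigma\colon\ \gr_\ell H^{-3-j}(\GC_3)\longrightarrow H_j(\Mod(\Sigma,n)),\qquad n=\chi(\Sigma)+\ell-1,
\end{equation}
to the homology of the mapping class group of $\Sigma$ with one puncture for each face. For $j=0$ these are the surface weight systems of \cite{BN}. In general the target is computed by the ribbon graph complex \cite{Kon,CV}, or by its unoriented version \cite{Bra}. We need two surfaces: the connected sum $N_3$ of three projective planes, and the orientable surface $S_2$ of genus two.

The proof rests on three observations. First, a sliding bubble is a puncture which travels along a closed curve. Second, if a handle of $\Sigma$ carries just one edge of the graph, then this edge can end \emph{inside} a passing bubble. This produces a Dehn twist about the handle. So $\rho_\Sigma$ sends sliding cocycles to classes of tori, spanned by commuting twists and point pushes. Third, the bracket with $\Theta$ adds a pair of punctures which rotate around each other while they sweep over the whole surface.

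In the homology of the configuration spaces of $\Sigma$, this last operation is multiplication by a class $w$ of degree $3$. Non-vanishing is then a short calculation with the monomials in Table~\ref{table}.

\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
degree $k$ & cocycle & $\Sigma$ & monomial\\
\midrule
$-6$ & $[\Theta,x]$ & $N_3$ & $w$\\
$-7,-11,-15,\ldots$ & $x$ & $N_3$ & $u_bv_b^r$, \ $r$ odd\\
$-10,-14,-18,\ldots$ & $[\Theta,x]$ & $N_3$ & $w\,u_bv_b^r$, \ $r$ odd\\
$-9,-13,-17,\ldots$ & $x$ & $S_2$ & $\sigma u_{b_1}u_{b_2}v_{b_3}^r$, \ $r$ even\\
$-12,-16,-20,\ldots$ & $[\Theta,x]$ & $S_2$ & $w\,\sigma u_{b_1}u_{b_2}v_{b_3}^r$, \ $r$ even\\
\bottomrule
\end{tabular}
\caption{The classes of Theorem~\ref{thm:main}. Here $x$ is a sliding cocycle or a difference of two, and the monomials are defined in Section~\ref{sec:conf}.}
\label{table}
\end{table}

\subsection{Comments}

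We prove nothing about the degrees $-4$, $-5$ and $-8$. The cohomology in these three degrees vanishes up to $11$ loops \cite{Wil}, so the list of exceptions in Theorem~\ref{thm:main} may be optimal. Our graphs are large, and we have not tried to make $C$ small.

Theorem~\ref{thm:main} shows that the groups $\gr_{2i+4}H^{-6}(\GC_3)$ are non-zero for large $i$. These contain the Pfaffian classes $[\tau_i]$ of \cite{BHP}. We do not decide whether those particular classes vanish.

Two tools are borrowed from elsewhere. The control of embeddings in Lemma~\ref{lem:frame} is a variant of Thomassen's argument for graphs of large edge-width \cite{Tho}. The calculations in configuration spaces use Knudsen's Lie algebra model \cite{Knu17,Knu18}.

\section{The odd commutative graph complex}

All homology and cohomology groups have real coefficients from now on.

\subsection{Conventions}

The complex $\GC_3$ is spanned by connected graphs with all valences at least $3$. An \emph{orientation} of a graph is an ordering, up to even permutations, of the set of all its vertices and half-edges. This is equivalent to the usual datum of a vertex order and edge directions. Isomorphic oriented graphs are identified, and reversing the orientation changes the sign.

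The coboundary $\delta$ sums over the vertices $v$, and over the unordered partitions of the half-edges at $v$ into two sets of size at least two. It splits $v$ into vertices $v',v''$ joined by an edge with half-edges $h',h''$. In the ordering, $v$ is moved to the front and replaced by $v',v'',h',h''$.

The \emph{excess} of a graph is $j=\sum_v(\operatorname{val}(v)-3)$, and its degree is $-3-j$. A vertex together with its half-edges has the parity of its excess. Hence these definitions also apply to graphs with labelled legs, and joining legs is a map of complexes on the tensor product. A trivalent graph is oriented by a cyclic order at each vertex. See \cite{CV} for details.

\subsection{Sliding cocycles}

Let $\Gamma$ be trivalent and oriented, and let $e,v,h$ be as in the introduction. Draw a neighbourhood of $v$ in the plane so that its cyclic order is counterclockwise. Orient $\Gamma_e$ and $\Gamma_v$ by making all new vertices counterclockwise.

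Let $\Gamma_h$ be obtained from $\Gamma_e$ by contracting the edge between $v$ and the bubble. Its four-valent vertex has three splittings. One of them is $\Gamma_e$. The other two are $\Gamma_v$, with equal signs because exchanging two parallel edges preserves the orientation. The two planar splittings of a four-valent vertex have opposite signs, since a cyclic permutation of four half-edges is odd. So we can orient $\Gamma_h$ such that \eqref{eq:basic} holds.

Let $C\subset\Gamma$ be a directed simple cycle which enters each of its vertices $v$ through $h^-(v)$ and leaves through $h^+(v)$. By \eqref{eq:basic}, the sum
\[
  s_C=\sum_{v\in C}\bigl(\Gamma_{h^+(v)}-\Gamma_{h^-(v)}\bigr)
\]
is closed. It only modifies $C$, so we may regard it as a cocycle of graphs with legs, the legs being the other half-edges at the vertices of $C$.

\begin{definition}
Let $C_1,\ldots,C_j$ be disjoint directed cycles in $\Gamma$. The \textbf{sliding cocycle} $x(\Gamma;C_1,\ldots,C_j)$ is obtained from $\Gamma$ by replacing each $C_i$ by $s_{C_i}$. It has degree $-3-j$ and $\ell(\Gamma)+j$ loops.
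\end{definition}

\subsection{The bracket with the theta graph}\label{sec:cancel}

The bracket $[\Theta,\Gamma]=\Theta\circ\Gamma\pm\Gamma\circ\Theta$ has two kinds of terms. A \emph{tripod term} adds a trivalent vertex joined to three vertices of $\Gamma$, which need not be distinct. An \emph{insertion term} replaces a vertex $v$ of $\Gamma$ by $\Theta$, and distributes the half-edges at $v$ over the two vertices of $\Theta$. We keep all of these terms, including those which cancel each other.

The map $[\Theta,\cdot\,]$ commutes with $\delta$ up to sign, and we need to recall how. Splitting a vertex in one of the terms above gives one of the following.
\begin{enumerate}[label=(\alph*)]
\item A tripod or insertion term for a graph in $\delta\Gamma$.
\item A graph in which $\Theta$ is inserted, or some ends of the tripod are attached, at a new vertex which subdivides an edge of $\Gamma$. It arises once from each end of this edge.
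\item A graph in which two ends of the tripod have been split off on their own, or in which the three edges of $\Theta$ have been separated at one end. It arises twice from tripod terms, or twice from insertion terms at the same vertex.
\item A \emph{lollipop} at a vertex $v$ of $\Gamma$, that is, a copy of $\Theta$ with one of its vertices joined to $v$ by an edge. It arises once from a tripod term, and once from an insertion term at $v$.
\end{enumerate}
In each of (b), (c) and (d), the two occurrences cancel.

\section{From graphs to mapping class groups}

\subsection{The complex of spines}

Let $\Sigma$ be a closed connected surface with $\chi(\Sigma)<0$, and let $P\subset\Sigma$ be a set of $n\geq1$ punctures. Let $\Mod(\Sigma,n)$ be the group of isotopy classes of \emph{all} diffeomorphisms which preserve $P$. They may permute the punctures and reverse an orientation.

A \emph{spine} is a graph in $\Sigma\setminus P$, with valences at least $3$, such that every complementary region (\emph{face}) is an open disc containing one puncture. The isotopy classes of spines label the cells of a regular cell complex $K$, dual to the arc systems which fill $\Sigma$, as in \cite{Har}. The closed cell of $\Gamma$ is a product of associahedra, one for each vertex, and its dimension is the excess of $\Gamma$. Its boundary consists of the spines obtained by splitting vertices inside $\Sigma$. The group $\Mod(\Sigma,n)$ acts on $K$ with finite stabilisers.

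\begin{lemma}\label{lem:orient}
The orientations of a spine $\Gamma$ can be identified with the orientations of its cell, compatibly with diffeomorphisms, in such a way that the cellular boundary consists of the terms of $\delta\Gamma$ which are splittings inside $\Sigma$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be trivalent, and choose a local orientation of $\Sigma$ at each vertex. This gives cyclic orders, hence an orientation of $\Gamma$. Multiply it by $-1$ for each edge along which the local orientations disagree. Changing the choice at one vertex changes one cyclic order and three edge ends, so the result is canonical.

Splitting vertices inside $\Sigma$ defines incidence numbers $\pm1$ between the cells of $K$. They satisfy $\partial^2=0$, since two splittings anticommute. The two ends of a $1$-cell occur with opposite signs with respect to the canonical orientations. On a regular cell complex, such a system of incidence numbers comes from a unique choice of orientations of the cells \cite[Ch.~IX, \S7]{Mas}. Uniqueness implies the compatibility with diffeomorphisms.
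\end{proof}

A \emph{ribbon structure} on an abstract graph $\Gamma$ is a thickening of $\Gamma$ to a compact surface, up to homeomorphisms which fix $\Gamma$. The surface need not be orientable. Capping its boundary circles with punctured discs gives a closed surface, which we call the \emph{type} of the ribbon structure. Define
\[
  \rho_\Sigma(\Gamma)\in C_*(K)_{\Mod(\Sigma,n)}
\]
to be the sum of the oriented cells given by all ribbon structures of type $\Sigma$ on $\Gamma$. A ribbon structure on a splitting of $\Gamma$ is the same as a ribbon structure on $\Gamma$ in which this splitting can be drawn. Hence $\rho_\Sigma$ is a chain map.

If a group $G$ acts on a cell complex $K'$ with finite stabilisers, and $E_*G$ is its bar resolution, there are maps
\begin{equation}\label{eq:zigzag}
  C_*(K')_G\xleftarrow{\ \simeq\ }\bigl(C_*(K')\otimes E_*G\bigr)_G\longrightarrow (E_*G)_G .
\end{equation}
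They are natural in $(G,K')$ and compatible with products. So a cycle on the left defines a class in $H_*(G)$. For a loop of $1$-cells, it is the class of the monodromy. Applied to $K$, this gives the map \eqref{eq:rho}.

\subsection{Subsurfaces}\label{sec:sub}

Every edge of a spine is crossed by a dual arc with ends in $P$. A \emph{cut} is a simple closed curve made of such arcs. Let $U\subset\Sigma$ be a compact subsurface bounded by disjoint cuts. The part of the spine in $U$ is a graph with legs. Spines of $U$ with these legs form a cell complex $K(U)$ as before.

Let $\Mod(U,P)$ be the mapping class group which fixes $\partial U$ pointwise and permutes the interior punctures. The kernel of the map which forgets these punctures is the braid group $\Br(U)$. Gluing subsurfaces along cuts gives equivariant maps
\[
  K(U)\times K(U')\longrightarrow K(U\cup U').
\]
Lemma~\ref{lem:orient} holds for $K(U)$ once a local orientation is chosen at each leg. Joining two legs then contributes a sign $-1$ if their local orientations disagree.

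When we compare several subsurfaces, we allow the interior punctures to move and apply \eqref{eq:zigzag} to the resulting groupoids. No base points need to be chosen.

\section{Homology classes of mapping class groups}

\subsection{Configuration spaces}\label{sec:conf}

Let $B_m(U)$ be the space of unordered configurations of $m$ points in the interior of a surface $U$, and let $B(U)=\bigsqcup_mB_m(U)$. Let $\cA(U)$ be the free graded commutative algebra on the following generators, which depend linearly on $\alpha$ and $\beta$:
\begin{itemize}
\item $u_\alpha$, of degree $2-i$ and weight $1$, for each $i$-form $\alpha$ twisted by the orientation sheaf;
\item $v_\beta$, of degree $3-i$ and weight $2$, for each untwisted $i$-form $\beta$.
\end{itemize}
All forms have compact support in the interior of $U$. The differential is $d=d_0+d_1$. Here $d_0$ is the derivation induced by the de Rham differential, and $d_1$ sums over all ways of replacing two factors $u_\alpha u_{\alpha'}$ by $\pm v_{\alpha\wedge\alpha'}$. This is the Chevalley--Eilenberg complex of forms with values in the free Lie algebra on the orientation line, placed in odd degree.

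\begin{thm}[Knudsen]\label{thm:knudsen}\leavevmode
\begin{enumerate}
\item The weight $m$ part of $\cA(U)$ is equivalent to the chain complex of $B_m(U)$, naturally for open embeddings and compatibly with disjoint unions \cite{Knu17,Knu18}.
\item Its homology is isomorphic to the weight $m$ part of $H(H(\cA(U),d_0),d_1)$ \cite[Theorem~1.1]{Knu17}.
\end{enumerate}
\end{thm}

Part (i) can also be seen directly, in the manner of \cite{Get}. The weight $m$ part computes the compactly supported cohomology of a complex of sheaves on the $m$th symmetric product of $U$, in which each factor $v$ stands for a doubled point. These factors anticommute. So every multiple point of a divisor contributes an acyclic two-term factor to the stalk. The complex therefore resolves the extension by zero of the orientation sheaf of $B_m(U)$, and Poincar\'e duality applies.

By (ii), the spectral sequence for the filtration by the number of factors $v$ degenerates at $E^2$. Thus a cycle which is homogeneous in this number is non-trivial as soon as its class in $H(\cA(U),d_0)$ is not a $d_1$-boundary.

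We use the following closed generators. We write $p=u_\alpha$ and $\sigma=v_\beta$ for $2$-forms of integral one supported in small discs. Multiplication by $p$ adds a point at rest. For a two-sided simple closed curve $b$, we write $u_b$ and $v_b$ for the generators given by $1$-forms dual to $b$ and supported near $b$. The sign of $u_b$ depends on a direction of $b$, and the sign of $v_b$ on a co-orientation. On a closed surface we set $w=v_1$, and on a closed oriented surface also $z=u_1$. The degrees are
\[
  |p|=0,\qquad |u_b|=|\sigma|=1,\qquad |v_b|=|z|=2,\qquad |w|=3 .
\]
Multiplication by $w$ is a chain map which commutes with diffeomorphisms. We sometimes omit powers of $p$, since they are determined by the weight.

\begin{lemma}\label{lem:annulus}
Let $A$ be an annulus with core $b$.
\begin{enumerate}
\item $H_1(B_m(A))$ is spanned by $u_b$ and $\sigma$, and the coefficient of $u_b$ is the total winding number. $H_2(B_m(A))$ is spanned by $v_b$ and $u_b\sigma$.
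\item The torus in $B_2(A)$ in which a close pair makes a half turn, and independently travels once around $A$, is a non-zero multiple of $v_b$.
\item The torus in $B_m(A)$ in which two points travel along disjoint copies of $b$, while the others rest, has a non-zero coefficient of $v_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Theorem~\ref{thm:knudsen}. The pairs of points on a fixed radial segment form a properly embedded open disc in $B_2(A)$. The torus in (ii) meets it transversally once, and so does the torus in (iii) if $m=2$. For general $m$, summing over all two-point subsets defines a map $H_2(B_m(A))\to H_2(B_2(A))$. It kills $u_b\sigma$ and sends the torus in (iii) to the one for $m=2$.
\end{proof}

\subsection{Two surfaces}\label{sec:surfaces}

For each of our two surfaces $\Sigma$ we fix the following data: a decomposition $\Sigma=V\cup R$ along curves, a group $\Tw\cong\Z^a$ of Dehn twists, a finite group $W$ of diffeomorphisms, a subgroup $W_0$ of index two, and an involution $\iota\in W_0$.

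\paragraph{The surface $N_3$.} We view it as the real blow-up of $\R^2/\Z^2$ at the origin. Then $\Mod(N_3)=\GL_2(\Z)$ \cite{BC}. Let $b=\R/\Z\times\{\frac12\}$ and $c=\{\frac12\}\times\R/\Z$. Let $V$ be an annulus around $b$, so that $R$ is a projective plane with two holes. We set $a=1$, and let $\Tw$ be generated by the twist about $b$. The group $W$ consists of the signed permutation matrices, $W_0$ consists of the diagonal ones, and $\iota=\operatorname{diag}(-1,1)$.

\paragraph{The surface $S_2$.} We view it as the curve $y^2=x^6-1$. The six arcs of the unit circle between the branch points lift to simple closed curves $b_1,c_1,b_2,c_2,b_3,c_3$. The $b_i$ cut $S_2$ into two pairs of pants $V$ and $R$. We set $a=3$, and let $\Tw$ be generated by the twists about the $b_i$. The group $W$ consists of all holomorphic and antiholomorphic automorphisms, and $W_0$ is the stabiliser of $b_1\cup b_2\cup b_3$. Let $\iota$ be the reflection which fixes the $c_i$ pointwise.

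\medskip
In both cases $\Tw$ is the mapping class group of $V$ relative to its boundary. The involution $\iota$ preserves $V$, $R$ and each of their boundary curves, and it reverses the direction of these curves.

Represent the generators of $\Tw$ by twists with disjoint supports inside $V$. For $U\supset V$, let $X(U)$ be the bundle over the torus $(S^1)^a$ with fibre $B(U)$ and these monodromies. Its components are aspherical. Their fundamental groups are the groups $\Mod(V,P)$ if $U=V$. If $U=\Sigma$, they are the preimages of $\Tw$ in the groups $\Mod(\Sigma,n)$, by the Birman exact sequence. Intersection with the fibre is a map
\[
  \fib\colon\ H_{a+q}(X(U))\longrightarrow H_a(\Tw;H_q(B(U)))\subset H_q(B(U)).
\]

\begin{proposition}\label{prop:detect}
There are a character $\varepsilon\colon W\to\{\pm1\}$ and linear maps
\[
  D\colon\ H_{a+q}(\Mod(\Sigma,n))\longrightarrow H_q(B_n(\Sigma))
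\]
such that $D=\Pi\circ\fib$ on classes from $X(\Sigma)$, where $\Pi=\sum_{g\in W}\varepsilon(g)g$. For $g\in W_0$, the sign $\varepsilon(g)$ is the determinant of conjugation by $g$ on $\Tw$.
\end{proposition}

\begin{proof}
The group $\Mod(\Sigma)$ has virtual cohomological dimension $a$ (see \cite{Har} for $S_2$). Hence the Birman sequence has an edge map $H_{a+q}(\Mod(\Sigma,n))\to H_a(\Mod(\Sigma);M)$, with $M=H_q(B_n(\Sigma))$. We compose it with a map $H_a(\Mod(\Sigma);M)\to M$ which is defined for every module $M$.

For $N_3$, let $\mathcal T$ be the upper half-plane and $\mathcal C$ the imaginary axis. For $S_2$, let $\mathcal T$ be Teichm\"uller space. Consider the locus where the six branch points lie on a circle or a line, and let $\mathcal C$ be its component through $y^2=x^6-1$. In both cases $\mathcal C$ is a properly embedded cell of codimension $a$. Its stabiliser is $W$, and its translates are disjoint and locally finite. Let $\varepsilon$ be the action of $W$ on its co-orientations. The required map is given by intersection numbers:
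\[
  C_a(\mathcal T)\otimes_{\Mod(\Sigma)}M\longrightarrow M,\qquad
  \gamma\otimes y\longmapsto\sum_{g\in\Mod(\Sigma)}(g\gamma\cdot\mathcal C)\,gy .
\]
To see that it restricts to $\Pi$ on $H_a(\Tw;M)=M^{\Tw}$, it suffices to find a cube $\gamma$ representing $[\Tw]$ which meets the translates of $\mathcal C$ in a single point, transversally, with this point on $\mathcal C$. For $N_3$, take a horizontal segment of length one at large height.

For $S_2$, take the curves with branch points $x_i\pm\eta e^{\mathrm i\pi t_i}$ for $t\in[-\frac12,\frac12]^3$, where $x_1,x_2,x_3$ are distinct real numbers and $\eta>0$ is small. If these six points were on a circle, the collinear points $x_i$ would be equidistant from its centre, which is impossible. They are on a line only for $t=0$. At this point, the imaginary part of a tangent vector to $\mathcal C$ is given by the values of a real polynomial $q$ of degree at most two. If the vector is also tangent to the cube, then $q(x+\eta)+q(x-\eta)$ vanishes at $x_1,x_2,x_3$, so $q=0$. Hence the intersection is transversal.

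Finally, let $g\in W_0$. The classes $[\Tw]\otimes y$ and $\det(g|_{\Tw})\,[\Tw]\otimes gy$ agree in $H_a(\Mod(\Sigma);M)$, so $\Pi y=\det(g|_{\Tw})\,\varepsilon(g)\,\Pi y$. For the generator $y$ of $M=\R[\Mod(\Sigma)/\Tw]$ we have $\Pi y\neq0$, and the last claim follows.
\end{proof}

We write $V\sqcup R$ for the union of the interiors of $V$ and $R$.

\begin{lemma}\label{lem:parity}
The involution $\iota$ acts on $H_q(B_n(V\sqcup R))$ by $(-1)^q$. If $a+q$ is odd, then $\Pi$ vanishes on the image of this group in $H_q(B_n(\Sigma))$.
\end{lemma}

\begin{proof}
The algebra $H(\cA(V\sqcup R),d_0)$ is generated by classes $p$ and $\sigma$, and by $u_b$ and $v_b$ for curves $b$ parallel to the boundary. The involution fixes the even generators $p,v_b$ and negates the odd generators $\sigma,u_b$. This proves the first claim. The second follows from $\Pi\iota=\varepsilon(\iota)\Pi=(-1)^a\Pi$.
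\end{proof}

\subsection{Non-vanishing}

\begin{proposition}\label{prop:nonzero}
Let $m\geq1$, and let $y\in\cA(\Sigma)$ be the cycle
\[
  y=\begin{cases}
  u_b\,v_b^r\,p^m\quad\text{with $r$ odd}&\text{if }\Sigma=N_3,\\
  \sigma\,u_{b_1}u_{b_2}\,v_{b_3}^r\,p^m\quad\text{with $r$ even}&\text{if }\Sigma=S_2.
  \end{cases}
\]
Then $\Pi y$ and $w\,\Pi y$ are non-zero in homology.
\end{proposition}

\begin{proof}
Both cycles are homogeneous in the number of factors $v$, so we may work in $H(\cA(\Sigma),d_0)$.

For $N_3$ this algebra is free on $p,u_b,u_c,v_b,v_c,w$, and $d_1=0$. The matrix $\operatorname{diag}(\epsilon_1,\epsilon_2)$ acts on $\Tw$ by $\epsilon_1\epsilon_2$, on $u_b$ by $\epsilon_1$, and on $v_b$ by $\epsilon_2$. As $r$ is odd, we get $\Pi y=4(u_bv_b^r\pm u_cv_c^r)p^m$, and both claims follow.

For $S_2$ the algebra is generated by $p,u_\gamma,z,\sigma,v_\gamma,w$ with $\gamma\in H_1(S_2)$. After normalising signs,
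\[
  d_1=Q\,\partial_z+\tfrac12\,w\,\partial_z^2+\sigma\Delta .
\]
Here $\Delta$ contracts two factors $u_\gamma$ with the intersection form. The odd derivation $Q$ satisfies $Qp=\sigma$ and $Qu_\gamma=v_\gamma$, and it kills the other generators.

Direct the $b_i$ so that $b_1+b_2+b_3=0$. Let $g\in W_0$ induce the permutation $\pi$ of these curves, and let it act on the orientation of $S_2$ by $o=\pm1$. Then $\varepsilon(g)=o\sgn\pi$. Furthermore, $g$ multiplies $\sigma$ by $o$ and $u_{b_1}u_{b_2}$ by $\sgn\pi$. As $r$ is even, the sum over $W_0$ is a positive multiple of
\[
  y_0=\sigma\,u_{b_1}u_{b_2}\,f\,p^m,\qquad f=v_{b_1}^r+v_{b_2}^r+v_{b_3}^r\neq0 .
\]
The sum over the other coset is a similar expression in the $c_i$. The $b_i$ and the $c_i$ span complementary Lagrangians. Give $u_\gamma$ and $v_\gamma$ \emph{charge} $+1$ on the first and $-1$ on the second, and give charge $0$ to the other generators. Then $d_1$ preserves the charge. So it suffices to show that $y_0$ and $wy_0$, which have charge $r+2$, are not boundaries. Note that the factors $u_\gamma$ of a monomial contribute a charge of at most $2$.

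A primitive of $y_0$ has degree $2r+4$ and $r$ factors among $\sigma,v_\gamma,w$. It must therefore be of the form $z\,u_{b_1}u_{b_2}f'p^{m+1}$, with $f'$ a polynomial in the $v_{b_i}$. Its boundary has the component $Q(u_{b_1}u_{b_2})f'p^{m+1}$ free of $\sigma$. This forces $f'=0$, a contradiction.

A primitive of $wy_0$ has degree $2r+7$ and $r+1$ factors among $\sigma,v_\gamma,w$. At least $r$ of them have charge $+1$. Apart from these and from powers of $p$, the possible monomials have the shapes
\[
  z^2uv,\qquad z^2\sigma uu,\qquad z\,uuuv,\qquad z\,w\,uu .
\]
So the primitive is $z^2A_1+zA_2p^m+zwA_3$, where the $A_i$ are free of $z$ and $w$, and $A_2$ is also free of $p$ and $\sigma$. We compare three components of its boundary with $wy_0$.
\begin{itemize}
\item The terms free of $z$ and $w$ give $Q(A_2p^m)=0$. The coefficient of $\sigma$ is $mA_2p^{m-1}$, so $A_2=0$.
\item The terms linear in $z$ and free of $w$ now give $QA_1=0$.
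\item The terms linear in $w$ and free of $z$ give $y_0=A_1\pm QA_3$.
\end{itemize}
Hence $Qy_0=0$. But $Qy_0=-\sigma\,Q(u_{b_1}u_{b_2})fp^m\neq0$.
\end{proof}

\section{Sliding cocycles on rigid graphs}

\subsection{Frames}

\begin{definition}
A \textbf{frame} is the trivalent graph $F$ dual to a triangulation of a closed surface, such that every face of $F$ has length at most $8$, and every cyclically reduced closed walk of length at most $8$ is the boundary of a face. We call the given ribbon structure on $F$ \textbf{standard}.
\end{definition}

Suppose that all vertices of a triangulation have degree $5$, $6$ or $8$. Suppose also that every cycle of length at most $8$ in $F$ lies in a disc with at most one vertex of degree other than $6$. Then $F$ is a frame. Indeed, a simple cycle in such a disc which is not a face has at least two edges pointing inwards. By Gauss--Bonnet, the edges pointing outwards outnumber these by at least five, so its length is at least $9$. A reduced closed walk which is not simple has length at least $10$.

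\begin{lemma}\label{lem:frame}
Consider a ribbon structure on a frame which has $\nu$ faces fewer than the standard one. Then $\nu\geq0$, with equality only for the standard structure. Every non-standard face has length at most $72\nu$.
\end{lemma}

\begin{proof}
In any ribbon structure on a trivalent graph, each pair of half-edges at a vertex occurs exactly once as a corner of a face. So no face is repeated. Suppose that $\mu$ standard faces are missing. Then there are $\mu-\nu$ non-standard faces, with the same total length as the missing ones. This length lies between $9(\mu-\nu)$ and $8\mu$, so $\mu\leq9\nu$. All claims follow, because the faces determine the ribbon structure.
\end{proof}

\subsection{The cocycles}\label{sec:cocycles}

The cuts of a frame are the simple closed edge paths of the triangulation. A \emph{strip} is an annulus between two disjoint cuts which consists of a single row of triangles. Its triangles form a cycle of $F$, the \emph{core} of the strip.

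Fix a large integer $M$ once and for all, and subdivide each face of an icosahedron into $M^2$ triangles. The result consists of two polar caps and a cylindrical belt. Given $r\geq0$, insert $2r+2$ further strips at each end of the belt. This triangulation defines a frame on the sphere, and its antipodal quotient defines a frame on the projective plane.

We now add $a$ edges, called \emph{links}. Their endpoints, called \emph{feet}, are new vertices which subdivide edges of frames. Feet on the same frame are chosen at distance at least $250$ from each other, from the pentagonal faces and from the inserted strips. There are two cases.
\begin{enumerate}[label=(\Roman*)]
\item $\Sigma=N_3$ and $r$ is odd. Take the frame on the projective plane. Add one link, with its first foot in the cap and its second foot in the belt.
\item $\Sigma=S_2$ and $r$ is even. Take two copies $F$ and $F'$ of the frame on the sphere. Add three links, with first feet on $F$ and second feet on $F'$. On $F$, the first two links end in the belt and the third ends in a cap.
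\end{enumerate}
Call the resulting trivalent graph $F^+$.

For each foot choose an adjacent hexagonal face. Its boundary is the \emph{foot cycle}. The hexagon of side $2$ in the triangulation, centred on this face, is the \emph{foot disc}. The \emph{sliding strips} are the $2r$ inserted strips nearest to the cap which contains a first foot. We slide bubbles along the $2a$ foot cycles and along the cores of the sliding strips. The number of these cycles is
\[
  j=2a+2r=\begin{cases}4,8,12,\ldots&\text{in case (I),}\\6,10,14,\ldots&\text{in case (II).}\end{cases}
\]

Let $e$ be an edge on the core of the next strip after the sliding strips. Insert any number of \emph{resting} bubbles into $e$, and call the result $\Gamma$. In case (II), let $e'$ be an edge of $F'$ away from the foot discs. We define
\begin{equation}\label{eq:x}
  x=\begin{cases}
  x(\Gamma;C_1,\ldots,C_j)&\text{in case (I),}\\
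  x(\Gamma_e;C_1,\ldots,C_j)-x(\Gamma_{e'};C_1,\ldots,C_j)&\text{in case (II),}
  \end{cases}
\end{equation}
where $\Gamma_e$ and $\Gamma_{e'}$ have one further resting bubble on the indicated edge.

\begin{lemma}\label{lem:rigid}
Every ribbon structure on $F^+$ has a type of Euler characteristic at most $\chi(\Sigma)$. Equality holds if and only if it is standard on the frames.
\end{lemma}

\begin{proof}
Adding an edge to a ribbon graph changes the number of faces by at most one. So it lowers the Euler characteristic of the type by $0$, $1$ or $2$. It lowers it by $2$ if the edge joins different faces.

The standard frames have total Euler characteristic $\chi(\Sigma)+2a$. Suppose that a ribbon structure on $F^+$ has Euler characteristic at least $\chi(\Sigma)$. Then its restriction to the frames has $\nu\leq2a\leq6$ faces fewer than the standard one. By Lemma~\ref{lem:frame}, all its faces have length at most $432$, so the feet lie on distinct faces. The Euler characteristic for $F^+$ is therefore $\chi(\Sigma)-\nu$, and the lemma follows.
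\end{proof}

Every graph in $x$ or in $[\Theta,x]$ reduces to $F^+$ by contracting and deleting edges. By Lemma~\ref{lem:rigid}, for a ribbon structure of type $\Sigma$ none of the deletions can raise the Euler characteristic. We conclude:
\begin{itemize}
\item[$(*)$] \emph{In every term of $\rho_\Sigma(x)$ and of $\rho_\Sigma([\Theta,x])$, the graph $F^+$ is cellularly embedded in $\Sigma$ with standard frames, and the deleted edges are drawn in its faces.}
\end{itemize}

\subsection{Their images in the mapping class group}\label{sec:images}

\begin{proposition}\label{prop:image}
The class $D(\rho_\Sigma x)$ is a non-zero multiple of $\Pi y$, with $y$ as in Proposition~\ref{prop:nonzero}.
\end{proposition}

\begin{proof}
\emph{Step 1: decomposition into annuli.}
Orient the foot discs, using orientations of the two spheres in case (II). Given the standard frames, a ribbon structure on $F^+$ is a choice of a side at each foot and a twisting sign for each link. The closed surface is obtained by making a hole in each foot disc, next to the foot, and gluing the holes in pairs. Each glued circle is the arc dual to a link, so it is a cut through one puncture. Each foot disc becomes a \emph{foot annulus}, whose homeomorphism type does not depend on the side.

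In case (I), both twisting signs give $N_3$. In case (II), we get $S_2$ exactly when the three signs agree. In either case there remains a single sign $s$.

Let $V\subset\Sigma$ be the union of the foot annuli, the cap which contains a first foot, the next $2r+1$ strips, and in case (II) the rest of the sphere of $F'$. Let $R$ be the closure of its complement. Then $\Sigma=V\cup R$ is diffeomorphic to the decomposition in Section~\ref{sec:surfaces}.

Contracting one edge of a bubble turns the other edge into a loop. The corners of $F^+$ at a given point lie in different faces, except for the two corners on either side of a link at its foot. By $(*)$, the loop therefore either bounds a disc in one corner, or it is parallel to the arc dual to a link. In particular, it does not cross any of the cuts which bound our annuli and strips.

It follows that the part of $\rho_\Sigma x$ with sign $s$ is the product of the fixed graph in $R$ with a cycle
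\[
  x_V^s\in C_j(K(V))_{\Mod(V,P)} .
\]
For each term of \eqref{eq:x}, this cycle is a product of $1$-cycles $\xi_A\in C_1(K(A))_{\Mod(A,P)}$, one for each foot annulus or sliding strip $A$. The $\xi_A$ do not depend on $s$. The product carries a factor $2$ for each resting bubble, and a factor $s^a=s$ from the links (Section~\ref{sec:sub}).

\emph{Step 2: the local cycles.}
Let $A$ be a sliding strip with core $C$. Each graph in $s_C$ has two embeddings, which differ by exchanging the parallel edges and give the same oriented cell. These cells form a loop, along which the puncture in the bubble travels once around $C$. So $\xi_A$ is $\pm2$ times this point push.

Now let $A$ be a foot annulus with foot cycle $C$. Two of the graphs in $s_C$ have their four-valent vertex at the foot. In these, the link is attached at one of the two vertices of the bubble. It can point to the inside of $C$, to the outside of $C$, or into the bubble. Accordingly, the cells of $\xi_A$ form three disjoint loops, each with multiplicity $\pm2$.
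\begin{enumerate}
\item The link points to the inside of $C$, and the bubble travels around $C$. One puncture is pushed once around the hole.
\item The link points to the outside of $C$, and the bubble travels around $C$. One puncture is pushed along a curve which is contractible in $A$.
\item The link points into the bubble. This loop has two $1$-cells, in which the foot passes the two vertices of the bubble. So the foot runs once around the inside of the bubble. The monodromy is $T_A^{\pm1}$, where $T_A$ is the Dehn twist along the boundary of the hole.
\end{enumerate}
Write $\Mod(A,P)=\langle T_A\rangle\times\Br(A)$. Let $\tau$ be the exponent of $T_A$, and let $\omega$ be the total winding number on $\Br(A)$. We have shown that
\begin{equation}\label{eq:foot}
  (\tau,\omega)(\xi_A)=(\pm2,\pm2).
\end{equation}

\emph{Step 3: the two signs contribute equally.}
A reflection of an annulus which preserves both boundary circles acts by $-1$ on $H_1(\Mod(A,P))$, because it negates the classes $T_A$, $u_b$ and $\sigma$. There is a homeomorphism between the punctured surfaces for $s=1$ and $s=-1$ which is such a reflection on the $a$ annuli at the second feet, and the identity on the other foot annuli and the sliding strips. In case (I), slide the second hole through the cross-cap. In case (II), reflect the sphere of $F'$. The resulting sign $(-1)^a$ cancels the change of the factor $s$. So both signs give the same class in $H_j(\Mod(\Sigma,n))$, and it remains to compute $\fib(x_V^s)$ for one of them.

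\emph{Step 4: the two ends of a link.}
Let $A$ and $A'$ be the foot annuli of a link. Their union is an annulus, and we use the coordinates $(\tau,\omega)$ on its mapping class group. After adding a multiple of $\tau$ to $\omega$, we may assume that $T_A$ has coordinates $(1,0)$. The twist $T_{A'}$ has coordinates $(\pm1,\pm1)$, since exactly one puncture lies between the two twist curves. By \eqref{eq:foot},
\[
  (\tau,\omega)(\tfrac12\xi_A)\equiv(1,1),\qquad(\tau,\omega)(\tfrac12\xi_{A'})\equiv(1,0)\pmod 2 .
\]
These two vectors have a non-zero determinant. For a central twist $T$, the map $\fib$ sends the torus of two commuting elements $T^ig$ and $T^{i'}g'$, with $g,g'$ braids, to $\pm(i[g']-i'[g])$. Hence the winding number of $\fib(\xi_A\times\xi_{A'})$ is $\pm4$ times this determinant. By Lemma~\ref{lem:annulus}(i), for the $i$th link we get
\[
  \fib(\xi_A\times\xi_{A'})=\kappa_iu_{b_i}+\lambda_i\sigma\qquad\text{with }\kappa_i\neq0,
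\]
where $b_1=b$ in case (I).

\emph{Step 5: the product.}
Group the sliding strips in adjacent pairs and apply Lemma~\ref{lem:annulus}(iii). Up to a non-zero factor, the fibre class of each term of \eqref{eq:x} is
\begin{equation}\label{eq:product}
  \prod_{i=1}^a(\kappa_iu_{b_i}+\lambda_i\sigma)\cdot\prod_{l=1}^r(\kappa'_lv_{b_a}+\lambda'_lu_{b_a}\sigma),\qquad\kappa_i,\kappa'_l\neq0,
\end{equation}
times one factor $p$ for each resting puncture. The factors in \eqref{eq:product} are supported in disjoint annuli, and each monomial in the expansion is a cycle.

In case (I) every untwisted $2$-form on $\Sigma$ is exact. So all monomials containing $\sigma$ are boundaries, and we are left with a non-zero multiple of $y$.

In case (II) the fibre class of $x$ is $(p_e-p_{e'})y_1$. Here $y_1$ is \eqref{eq:product} times the common resting punctures, and $p_e,p_{e'}$ are the punctures in the extra bubble. Join these two points by a path in $V$ which crosses the annulus of the third link and the sliding strips, and no other foot annulus. Choose a $1$-form $\alpha$ supported near this path with $d_0u_\alpha=p_e-p_{e'}$. The boundary $d(u_\alpha y_1)$ shows that $(p_e-p_{e'})y_1$ is homologous to the sum of all ways of replacing a factor $u_{b_3}$ in $y_1$ by $\pm\sigma$. Any two factors $\sigma$ are homologous up to sign and have odd degree, so monomials containing two of them are boundaries. The only remaining term is
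\[
  \pm\,\kappa_1\kappa_2\kappa_3\,\kappa'_1\cdots\kappa'_r\cdot\sigma\,u_{b_1}u_{b_2}v_{b_3}^r\,p^m .
\]
In both cases $m\geq1$, and Proposition~\ref{prop:detect} completes the proof.
\end{proof}

\section{The bracket with the theta graph on surfaces}

The aim of this section is the following formula.

\begin{proposition}\label{prop:theta}
For the cocycle $x$ in \eqref{eq:x} there is a constant $c\neq0$ with
\[
  D\bigl(\rho_\Sigma[\Theta,x]\bigr)=c\,w\cdot D(\rho_\Sigma x).
\]
\end{proposition}

We will not need to compute the terms of $[\Theta,x]$ near the sliding bubbles. Instead we split the cycle into two chains and identify their common boundary.

\subsection{Splitting the cycle}

Along each boundary circle of $R$ there is a strip $L_i\subset R$, which we call a \emph{collar}. It is the last inserted strip, or the ring around a foot disc. Let $L=\bigsqcup_iL_i$ and $V^+=V\cup L$. A face is \emph{inner} if its puncture lies in the interior of $R$. All vertices of an inner face lie in $R$.

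The sign $s$ records whether the orientations chosen around the first and second feet agree in the orientable surface $V^+$. By $(*)$ it is also defined for the terms of $\rho_\Sigma[\Theta,x]$, and splitting a vertex does not change it. Fix $s$, and write the corresponding part of $\rho_\Sigma[\Theta,x]$ as $Y_1+Y_2$. Here $Y_1$ consists of the tripods in inner faces and the insertions at vertices of $R$, and $Y_2$ consists of all other terms.

By $(*)$, a tripod lies in a single face. The three corners at a vertex of $R$ lie in different faces, so an insertion at this vertex is drawn in a small disc. Hence
\[
  Y_1=\eta\times x_V^s,\qquad\eta=\sum_{f\text{ inner}}\eta_f+\sum_{v\in R}\eta_v\ \in\ C_3(K(R))_{\Br(R)} .
\]
The chain $\eta_f$ is the sum of all planar tripods in $f$, and $\eta_v$ is the sum of all planar insertions at $v$. These chains modify a fixed embedded graph inside discs. This is why they are defined modulo the braid group, and not only modulo $\Mod(R,P)$.

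The terms of $Y_2$ leave the complement of $V^+$ unchanged. So we may regard $Y_2$ as an element of $C_{j+3}(K(V^+))_{\Mod(V^+,P)}$.

Now consider the boundaries of $Y_1$ and $Y_2$, using the list in Section~\ref{sec:cancel}. The terms (a) add up to zero in each of them, because every $s_C$ is closed as a graph with legs. Two tripod terms which cancel in (b) or (c) lie in the same face. So the only cancelling pairs with one member from $Y_1$ and one from $Y_2$ are:
\begin{itemize}
\item $\Theta$ inserted on an edge which crosses $\partial R$;
\item a lollipop at a vertex of $R$, drawn in a face which is not inner.
\end{itemize}
Both take place in a collar. Therefore
\begin{equation}\label{eq:MV}
  \partial Y_1=\zeta\times x_V^s=-\partial Y_2,\qquad\zeta=\partial\eta=\sum_i\zeta_i,
\end{equation}
with $\zeta_i\in C_2(K(L_i))_{\Br(L_i)}$. The two equalities hold in the complexes in which $Y_1$ and $Y_2$ were defined. Each $\zeta_i$ is a cycle, since the cancellations in $\partial\partial\eta=0$ are local. In the terms of $\zeta_i$, the only interior punctures of $L_i$ are those in the two bigons of $\Theta$. So $\zeta_i$ defines a class in $H_2(B_2(L_i))$.

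\begin{lemma}\label{lem:collar}
Let $b$ be the core of $L_i$, co-oriented towards $V$. Then $[\zeta_i]=c_0v_b$, where $c_0\neq0$ does not depend on $i$ or $s$.
\end{lemma}

\begin{proof}
The chain $\zeta_i$ depends only on the strip. Cone off the boundary circle of $L_i$ which faces away from $V$. This gives a triangulated disc $U$. Sum the chains $\eta_v$ over all vertices of its dual graph. The cancellations (b) and (c) give
\[
  \partial\sum_{v\in U}\eta_v=\zeta_i+\sum_f\Lambda_f ,
\]
where $f$ runs over the faces in the interior of $U$, and $\Lambda_f$ is the sum of the lollipop terms drawn in $f$.

A lollipop has two four-valent vertices, so its cell is a square. In one direction, the base of the stem passes a corner of $f$. In the other direction, the stem passes a vertex of $\Theta$, which exchanges the two bigons by a half turn. The squares for all corners of $f$ therefore form the torus of Lemma~\ref{lem:annulus}(ii), running around the puncture of $f$.

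The terms which give the same square differ by automorphisms of $\Theta$. These preserve its orientation, so the terms do not cancel. Their total coefficient is computed near one trivalent vertex, so it is the same for every corner. Thus $\Lambda_f$ is a fixed non-zero multiple of this torus.

In all these chains the original punctures of $U$ stay in place. Forget all of them except the cone point $o$. We obtain a relation in $H_2(B_2(U\setminus\{o\}))\cong H_2(B_2(L_i))$. If $f$ does not contain $o$, then $\Lambda_f$ is supported in a disc, and it vanishes because $B_2(\R^2)\simeq S^1$. Hence $[\zeta_i]=-[\Lambda_f]$ for the face $f$ containing $o$, and Lemma~\ref{lem:annulus}(ii) applies.
\end{proof}

\subsection{Proof of Proposition \ref{prop:theta}}

Consider the commutative square of bundles over $(S^1)^a$
\[
\begin{array}{ccc}
X(V\sqcup L)&\longrightarrow&X(V^+)\\
\downarrow&&\downarrow\\
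X(V\sqcup R)&\longrightarrow&X(\Sigma),
\end{array}
\]
in which each map adds those resting punctures which are interior in the target but not in the source. By \eqref{eq:MV} and the naturality of \eqref{eq:zigzag}, the chains $Y_1$ and $Y_2$ define a class $\xi$ of degree $j+3$ in the homotopy pushout of the three spaces other than $X(\Sigma)$. Its Mayer--Vietoris boundary is $[\zeta]\times[x_V^s]$. Its image in $H_{j+3}(\Mod(\Sigma,n))$ is $[Y_1+Y_2]$.

The homotopy pushout is again a bundle over $(S^1)^a$, whose fibre $B'$ is the homotopy pushout of the fibres. Intersection with the fibre commutes with the Mayer--Vietoris boundary, up to a sign which depends only on degrees.

Let $y_s\in\cA(V)$ be a cycle which represents $\fib(x_V^s)$. Choose a function $\varphi$ on $\Sigma$ which is $0$ near $V$ and $1$ near the closure of $R\setminus L$. By Lemma~\ref{lem:collar}, the class $\fib(\xi)\in H_*(B')$ has boundary $\pm c_0\,v_{d\varphi}\,y_s$.

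We can write down another class with this boundary. By Theorem~\ref{thm:knudsen}(i), the square of fibres is modelled by the complexes $\cA$. Each added puncture becomes a factor $p$ in a small disc, and we omit these factors. The function $\varphi$ has compact support in the interior of $R$, and $1-\varphi$ has compact support in the interior of $V^+$. With a common sign,
\[
  d(v_\varphi\,y_s)=\pm v_{d\varphi}\,y_s\ \text{ in }\cA(V\sqcup R),\qquad
  d(v_{1-\varphi}\,y_s)=\mp v_{d\varphi}\,y_s\ \text{ in }\cA(V^+).
\]
These two chains define a class in $H_*(B')$, whose image in $\cA(\Sigma)$ is $(v_\varphi+v_{1-\varphi})y_s=w\,y_s$.

Two classes in $H_*(B')$ with the same boundary differ by classes from $B(V\sqcup R)$ and $B(V^+)$. Since $V^+$ is isotopic to $V$, we conclude that
\begin{equation}\label{eq:fibre}
  \fib(\xi)=c\,w\,y_s+y'\qquad\text{in }H_{j+3-a}(B_n(\Sigma)),
\end{equation}
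where $y'$ comes from $B_n(V\sqcup R)$, and $c=\pm c_0$ does not depend on $s$. As $j$ is even, Lemma~\ref{lem:parity} gives $\Pi y'=0$. By Proposition~\ref{prop:detect},
\[
  D\bigl(\rho_\Sigma[\Theta,x]\bigr)=\sum_s c\,w\,\Pi y_s=c\,w\cdot D(\rho_\Sigma x),
\]
as claimed.\qed

\subsection{Classes in degree \texorpdfstring{$-6$}{-6}}

It remains to treat $j=0$. Take a large torus with an equilateral triangulation, remove a large regular hexagon, and identify opposite points of its boundary. All vertices have degree $6$ or $8$, and we obtain a frame $F$ on $N_3$.

\begin{proposition}\label{prop:six}
Let $x$ be the graph $F$ with any number of bubbles inserted into a suitable edge. Then $[\Theta,x]\neq0$ in $H^{-6}(\GC_3)$.
\end{proposition}

\begin{proof}
Choose three adjacent non-separating strips in the flat part of the torus. Let $V$ be the middle one, put the bubbles on its core, and use the other two as collars. By Lemma~\ref{lem:frame}, the statement $(*)$ holds with $F^+=F$.

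There are no links, so all terms of $\rho_{N_3}[\Theta,x]$ are modifications of a fixed embedded graph inside discs. Hence $Y_2$ is also defined modulo the braid group. The proof of \eqref{eq:fibre} now applies with the spaces $B(U)$ in place of $X(U)$. It shows that $\rho_{N_3}[\Theta,x]$ is the image of a class
\[
  c\,w\,p^{n-2}+y'\in H_3(B_n(N_3)),\qquad c\neq0,
\]
where $\iota y'=-y'$ by Lemma~\ref{lem:parity}. So $y'$ vanishes in the coinvariants of $\Mod(N_3)=\GL_2(\Z)$. By Theorem~\ref{thm:knudsen}, there is a decomposition of $\GL_2(\Z)$-modules
\[
  H_3(B_n(N_3))=\R\,w\,p^{n-2}\ \oplus\ \langle u_b,u_c\rangle\otimes\langle v_b,v_c\rangle\,p^{n-3},
\]
with trivial action on the first summand. Hence our class is non-zero in the coinvariants. These inject into $H_3(\Mod(N_3,n))$, because $\GL_2(\Z)$ has virtual cohomological dimension one.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:bracket}}

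Let $k=-3-j$, where $j=0$, or $j\geq4$ is even. For $j=0$, take $x$ from Proposition~\ref{prop:six}. For $j\geq4$, take $x$ from \eqref{eq:x}. In the latter case, Propositions~\ref{prop:image} and~\ref{prop:theta} show that $D(\rho_\Sigma[\Theta,x])$ is a non-zero multiple of $w\,\Pi y$, which is non-zero by Proposition~\ref{prop:nonzero}. So $[\Theta,x]\neq0$ in cohomology. In case (II), the same then holds for one of the two sliding cocycles in \eqref{eq:x}.

Since $M$ is fixed, the number of vertices of our frames is bounded by a linear function of $r$. Without resting bubbles, the loop order of $x$ is therefore at most $C|k|$ for an absolute constant $C$. Each resting bubble adds one loop, so every larger loop order occurs. This proves Theorem~\ref{thm:bracket}.

The source and the target of a non-zero map are both non-zero. The sources account for the degrees $-3,-7,-9,-11,\ldots$, and the targets for $-6,-10,-12,-14,\ldots$. Together these are all $k\leq-3$ other than $-4$, $-5$ and $-8$, which proves Theorem~\ref{thm:main}.\qed

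\end{document}
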